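\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\tE}{\tilde{\mathbf{E}}}
\newcommand{\tP}{\tilde{\mathbf{P}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ONE}{\mathbf{1}}

\begin{document}

\title[Localization length on regular trees]{Localization length of the Anderson model on regular trees}
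\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on the $(K+1)$-regular tree, and the distance between two points drawn independently from the square of an eigenfunction. At every localized energy inside the spectrum, and for any strength of the disorder, we prove that the averaged law of this distance is asymptotic to $r^{-3/2}$ times an exponential. On the line, this is the form predicted by Gogolin. On the Bethe lattice, we show that the bound $r^{-3/2}$ holds uniformly up to the mobility edge, that the exponential factor disappears at the edge, and that the inverse participation ratio stays away from zero. This confirms predictions of Efetov, Zirnbauer and Mirlin--Fyodorov. The proof adapts an argument of Dunlap--Gu--Li \cite{DGL} for directed polymers.

\medskip
\noindent\textsc{Keywords:} Anderson localization, Bethe lattice, mobility edge, exponential functional.
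\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $\T$ be the tree in which every vertex has $K+1$ neighbors, where $K\ge1$. Thus $\T=\Z$ if $K=1$. Fix a vertex $0$, and write $|x|$ for the distance from $0$ to $x$. The Anderson model is the operator on $\ell^2(\T)$ given by
\begin{equation}\label{e.H}
H\psi(x)=\sum_{y\sim x}\psi(y)+V(x)\psi(x).
\end{equation}
The $V(x)$ are i.i.d., with a lower semicontinuous density $\varrho$ that satisfies
\[
\varrho(v)\le \frac{C_0}{1+v^2}.
\]
Uniform, Gaussian and Cauchy laws of any width are allowed. We write $\EE$ and $\PP$ for the expectation and probability over $V$. Almost surely, the spectrum of $H$ is the closure of the open set
\[
\cI=\{\varrho>0\}+(-2\sqrt K,2\sqrt K).
\]

Let $H^+$ be the same operator on the rooted tree in which every vertex has $K$ children, and let $\mu^+$ be its spectral measure at the root. Put
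\[
W(E)=\int\frac{\mu^+(dt)}{(E-t)^2},\qquad
\cL=\{E\in\R: W(E)<\infty\text{ almost surely}\}.
\]
This set is the localized phase. By the criterion of Simon--Wolff \cite{SW}, recalled in Lemma~\ref{l.formula}, the spectral measure of $H$ at $0$ is almost surely pure point on $\cL$ and continuous off $\cL$. A boundary point of $\cL$ that lies in $\cI$ is called a \emph{mobility edge}.

For an atom $E$ of this spectral measure, let $\psi_E$ be the normalized projection of $\delta_0$ on the eigenspace. Then $\psi_E^2$ is a random probability density on $\T$, and we ask how far apart two independent samples from it are. Since the tree is homogeneous, we may place the first sample at $0$. Define $n$ and $p$ by
\begin{equation}\label{e.defp}
\begin{aligned}
\EE\sum_{E\in B}\psi_E(0)^2&=\int_B n(E)\,dE,\\
\EE\sum_{E\in B}\psi_E(0)^2\psi_E(x)^2&=\int_B p(|x|,E)\,dE,
\end{aligned}
\end{equation}
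for Borel sets $B\subset\cL$. Lemma~\ref{l.formula} shows that these densities exist and fixes their values at every $E\in\cL$. By Wiener's theorem, the second line is also the long-time average of the transition probability $\EE|\langle\delta_x,e^{-itH}\ONE_B(H)\delta_0\rangle|^2$.

Following \cite{DGL}, we call the distance between the two samples the \emph{localization length}. Its annealed law at energy $E$ is
\[
\bar g(r,E)=\#\{x:|x|=r\}\,\frac{p(r,E)}{n(E)},\qquad r=0,1,2,\dots
\]
In particular, $\bar g(0,E)$ is the averaged inverse participation ratio.

\begin{theorem}\label{t.main}
The set $\cL\cap\cI$ is closed in $\cI$, and $\bar g(r,\cdot)$ is continuous on it for each $r$. There is a continuous function $\lambda:\cL\cap\cI\to(0,1/K]$, given by \eqref{e.lambda} below, such that for every $E\in\cL\cap\cI$,
\begin{equation}\label{e.tail}
r^{3/2}\,(K\lambda(E))^{-r}\,\bar g(r,E)\to c(E)\in(0,\infty)\qquad\text{as }r\to\infty.
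\end{equation}
For every compact $I\subset\cI$ there is $C<\infty$ such that
\begin{equation}\label{e.unif}
\bar g(0,E)\ge \frac1C,\qquad \bar g(r,E)\le \frac{C}{r^{3/2}}
\qquad\text{for all }E\in\cL\cap I,\ r\ge1.
\end{equation}
If $K=1$, then $\cI\subset\cL$ and $\lambda<1$. If $E_c$ is a mobility edge, then $K\lambda(E_c)=1$, so that
\begin{equation}\label{e.edge}
r^{3/2}\,\bar g(r,E_c)\to c(E_c)\in(0,\infty).
\end{equation}
\end{theorem}

\subsection{Context}

In one dimension, Gogolin \cite{Gog} computed the averaged profile $p(\cdot,E)$ in the limit of weak disorder, and found an exponential tail with the prefactor $r^{-3/2}$. Kolokolov \cite{Kol} later gave a path integral derivation. On the mathematical side, exponential upper bounds go back to Kunz--Souillard \cite{KS}. The shape of a typical eigenfunction at weak disorder or high energy was found by Rifkind--Vir\'ag \cite{RV} and Dumaz--Labb\'e \cite{DL}. These results do not give the tail of the averaged profile. Theorem~\ref{t.main} shows that Gogolin's form holds at every fixed disorder.

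For $K\ge2$ there is a phase transition, first analyzed by Abou-Chacra, Anderson and Thouless \cite{AAT}. Efetov \cite{Efe} and Zirnbauer \cite{Zir} studied its critical behavior for the sigma model, and Mirlin--Fyodorov \cite{MF} did so for \eqref{e.H}; see also \cite{TM}. They predicted that in the localized phase
\[
p(r,E)\approx r^{-3/2}K^{-r}e^{-r/\zeta(E)},
\]
where $\zeta$ diverges at the mobility edge. They also predicted that the eigenfunctions do not spread out as the edge is approached, so that the inverse participation ratio has a positive limit and then drops to zero. In finite dimension, by contrast, it is expected to vanish continuously. Theorem~\ref{t.main} proves these statements, with $\zeta=-1/\log(K\lambda)$.

The rigorous theory on trees has mostly been concerned with locating the phases. Localization at large disorder or extreme energies is due to Aizenman--Molchanov \cite{AM} and Aizenman \cite{Aiz}, and absolutely continuous spectrum at weak disorder is due to Klein \cite{Kle}. Hence mobility edges exist for every $K\ge2$, for instance for Gaussian potentials of small variance. Aizenman--Warzel \cite{AW} gave nearly complementary criteria for the two phases. Under their assumptions, these contain the inequality $K\lambda\le1$ for almost every localized energy. Building on this and on Bapst \cite{Bap}, Aggarwal--Lopatto \cite{AL} proved for large $K$ and unbounded potentials that the phases are separated by finitely many edges, which they locate through a transfer operator. For the related $\mathbb H^{2|2}$ model on trees, critical behavior was obtained by Poudevigne--Wildemann \cite{PW}. To our knowledge, the asymptotics \eqref{e.tail} and \eqref{e.edge}, and the bounds \eqref{e.unif} up to the edge, are new.

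Our approach comes from the work of Dunlap--Gu--Li \cite{DGL} on the continuum directed polymer. Seen from its mode, the endpoint density of that model converges to a normalized exponential of a Bessel-3 process \cite{DZ}. To compute its two-point function, they close the line into a circle, on which the Bessel process becomes a Brownian bridge seen from its maximum. Invariance under rotations then moves the observer from the random maximum to a fixed point, at the price of an exact factor of the length. What remains is an exponential functional, and Yor's formula shows that its tail exponent is $\frac32$.

We use the same plan for eigenfunctions. Seen from a fixed vertex, $p(r,E)$ is the mean reciprocal of an exponential functional along a path. A change of measure removes the drift of the exponent and produces the factor $\lambda^r$. The functional then forces both ends of the path to lie near its maximum. We cut the path into i.i.d.\ blocks and use invariance under their cyclic rotations. This replaces the constraint by the factor $1/r$, times the probability $r^{-1/2}$ that the path closes up. The exact form of this statement is Spitzer's formula \cite{Spi}, which plays the role of Yor's formula here. The estimate \eqref{e.middle} corresponds to the truncation in \cite[Section~3.1]{DGL}.

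Spitzer's formula has been used in a similar way for random walks on the affine group \cite{LPP} and for subcritical branching processes in a random environment \cite{GL,GKV}. The exponent $\frac32$ also appears in Bougerol's local limit theorem on $SL_2(\R)$ \cite{Bou}. What is specific to the Bethe lattice is that $r^{-3/2}$ is summable. The sum over the whole tree therefore converges even when $K\lambda=1$, as it does for a branching random walk in the boundary case.

\section{Reduction to an exponential functional}

We first express $p(r,E)$ through a Markov chain. For $\operatorname{Im}\zeta>0$, let $f_\zeta=(\zeta-H^+)^{-1}\delta_o$, where $o$ is the root, and let $\Gamma(\zeta)=f_\zeta(o)$. Write $\Gamma_x$ and $W_x$ for the quantities $\Gamma$ and $W$ of the subtree rooted at $x$, and $x^-$ for the parent of $x$. With the convention $f_\zeta(o^-)=1$, the Schur complement formula gives
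\begin{equation}\label{e.rec}
\frac1{\Gamma_x}=\zeta-V(x)-\sum_{y:\,y^-=x}\Gamma_y,\qquad f_\zeta(x)=\Gamma_x\,f_\zeta(x^-).
\end{equation}
If $W(E)<\infty$, then $f_{E+i\eta}$ converges in $\ell^2$, as $\eta\downarrow0$, to a real vector $f_E$ with $\|f_E\|^2=W(E)$. For $E\in\cL$, the relations \eqref{e.rec} hold almost surely at $\zeta=E$, because $V(x)$ has a density.

Removing $0$ from $\T$ leaves $K+1$ rooted trees. Let $u$ be equal to $1$ at $0$ and to $f_E$ on each of them, and let $\Sigma=\sum_{x\sim0}\Gamma_x$.

\begin{lemma}\label{l.formula}
The spectral measure of $H$ at $0$ is almost surely pure point on $\cL$ and continuous off $\cL$. The identities \eqref{e.defp} hold with
\begin{equation}\label{e.np}
n(E)=\EE\,\varrho(E-\Sigma),\qquad p(|x|,E)=\EE\Big[\varrho(E-\Sigma)\frac{u(x)^2}{\|u\|^2}\Big].
\end{equation}
If $K=1$, then $\cL$ has full Lebesgue measure.
\end{lemma}

\begin{proof}
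For almost every $E$, the boundary values $\Gamma_x(E+i0)$ are almost surely finite and nonzero. Then $W=|\Gamma|^2(1+\sum_{x^-=o}W_x)$ by \eqref{e.rec}, so $\PP(W(E)<\infty)$ equals its own $K$-th power. If $K\ge2$, it is therefore $0$ or $1$. If $K=1$, it is $1$ for almost every $E$, since the Lyapunov exponent is positive \cite{SW}.

Condition on the potential off $0$, and let $\mu_v$ be the spectral measure at $0$ when $V(0)=v$. Its Stieltjes transform is $(\zeta-v-\Sigma(\zeta))^{-1}$. Let $\mathcal D$ be the set of $E$ with $W_x(E)<\infty$ for all $x\sim0$. By the first paragraph, $\mathcal D$ and $\cL$ almost surely differ by a null set.

We use three facts on rank one perturbations \cite{SW}. All atoms of $\mu_v$ lie in $\mathcal D$. On $\mathcal D$, the measure $\mu_v$ is pure point and is carried by the solutions of $E-\Sigma(E)=v$. Finally, $\int\mu_v(dE)\,dv=dE$. They give the first assertion, and also, for measurable $F\ge0$,
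\[
\int\varrho(v)\sum_E\mu_v(\{E\})F(E)\,dv=\int_{\mathcal D}\varrho(E-\Sigma(E))F(E)\,dE.
\]
At an atom, the projection of $\delta_0$ is $\lim_{\eta\downarrow0}i\eta(E+i\eta-H)^{-1}\delta_0=u/\|u\|^2$, so $\psi_E^2=u^2/\|u\|^2$. Take $F=\ONE_B$ and $F=\ONE_B\,u(x)^2/\|u\|^2$, and average.
\end{proof}

Summing \eqref{e.np} over $x$ shows that
\begin{equation}\label{e.sumrule}
\sum_{r\ge0}K^rp(r,E)\le n(E)\le C_0.
\end{equation}

Fix $E\in\cL$ and a path $0=x_0,x_1,\dots,x_{r+1}$ leading away from $0$. We read it backwards. For $1\le j\le r$, put
\[
\xi_j=E-V(x_{r+1-j})-\sum_y\Gamma_y,\qquad w_j=1+\sum_yW_y,
\]
where $y$ runs over the $K-1$ children of $x_{r+1-j}$ that are off the path. The pairs $(\xi_j,w_j)$ are i.i.d. Let $\varphi_j$ be proportional to $u(x_{r+1-j})$, with $\varphi_0^2+\varphi_1^2=1$. Then $\varphi_{j+1}=\xi_j\varphi_j-\varphi_{j-1}$. Define
\[
z_j=\frac{\varphi_{j+1}}{\varphi_j},\qquad S_j=\frac12\log(\varphi_j^2+\varphi_{j+1}^2),\qquad S_n^*=\max_{0\le j\le n}S_j.
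\]
So $z_j=\xi_j-1/z_{j-1}$ is a Markov chain on the projective line, and it starts from $z_0=1/\Gamma_{x_{r+1}}$, which is independent of the pairs $(\xi_j,w_j)$. We write $\EE_z$ when the chain starts from a fixed $z\ne0$, possibly $z=\infty$.

Let $\Sigma'=\sum\Gamma_y$ and $w'=1+\sum W_y$, with sums over the $K$ neighbors of $0$ other than $x_1$. Formula \eqref{e.np} becomes
\begin{equation}\label{e.expfun}
\begin{gathered}
p(r,E)=\EE\,\frac{\varphi_1^2\,\varrho(E-\Sigma'-1/z_r)}{D_r},\\
D_r=W_{x_{r+1}}\varphi_1^2+\sum_{j=1}^rw_j\varphi_j^2+w'\varphi_{r+1}^2.
\end{gathered}
\end{equation}
This is our exponential functional. Since $W\ge\Gamma^2$, we have
\begin{equation}\label{e.Dlower}
D_r\ge\sum_{j=0}^{r+1}\varphi_j^2\ge e^{2S_r^*}.
\end{equation}

From now on we fix $E_0\in\cI$ and a small compact neighborhood $\cN\subset\cI$ of $E_0$. Unless we say otherwise, the constants $c,C>0$ are uniform in $E\in\cN\cap\cL$ and in the starting point $z$.

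\begin{lemma}\label{l.xi}
The densities of $\xi_1$ and $\Gamma$ are at most $C/(1+t^2)$. If $\cN$ is small enough, there is an interval $J$ with closure in $(-2,2)$ such that, for each $E\in\cN\cap\cL$, the law of $(\xi_1,w_1)$ dominates $c\,\mathrm{Leb}|_J\otimes\kappa$ for some probability measure $\kappa$.
\end{lemma}

\begin{proof}
By \eqref{e.rec}, the density of $1/\Gamma$ is at most $C_0$, so that of $\Gamma$ is at most $C_0/t^2$. If a sum of at most $K+1$ independent terms equals $t$, one of them has modulus at least $|t|/(K+1)$. Hence $\xi_1$ and $1/\Gamma$ have densities at most $C/(1+t^2)$, and then so does $\Gamma$.

Choose $v_0$ with $\varrho(v_0)>0$ and $|E_0-v_0|<2\sqrt K$. Then $\varrho\ge c$ near $v_0$. If $K=1$, we take for $J$ a small interval around $E_0-v_0$.

Let $K\ge2$. We claim that for each open interval $Q$, the probability $\PP(\Gamma\in Q)$ is bounded below on $\cN\cap\cL$. The laws of $\Gamma$ are tight, so it suffices to show that any weak limit $\nu$, taken along energies that converge to some $E\in\cN$, has full support. The law $\nu$ solves the distributional equation in \eqref{e.rec}, so it has no atoms. Moreover, if $\varrho(v)>0$, its support is mapped into itself by $t\mapsto1/(E-v-Kt)$, away from the pole. Since $E\in\cI$, we can choose $v$ so that this map is conjugate to an irrational rotation. The support is uncountable, so it contains a point whose orbit avoids the pole. This orbit is dense, which proves the claim.

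By the claim, the sum $\sum_y\Gamma_y$ in $\xi_1$ lies in any prescribed small interval around $E_0-v_0$ with probability at least $c$. Given such a sum, and given $w_1$, the density of $\xi_1$ is at least $c$ on a small interval $J$ around $0$. Take for $\kappa$ the law of $w_1$ conditioned on this event.
\end{proof}

The theorem rests on the next proposition, which is proved in Section~\ref{s.asy}.

\begin{proposition}\label{p.main}
For $E\in\cN\cap\cL$, there is $\lambda=\lambda(E)\in[c,1)$ such that
\begin{equation}\label{e.lambda}
c\lambda^n\le\EE_ze^{-S_n}\le C\lambda^n\qquad\text{for all }n.
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] for each $\eps>0$, $\ \EE_z\big[e^{-S_n}e^{-\eps(2S_n^*-S_n)}\big]\le C_\eps(1+n)^{-3/2}\lambda^n$;
\item[(ii)] $\limsup_{r\to\infty}p(r,E)^{1/r}\ge\lambda$;
\item[(iii)] if $\EE W(E)^s<\infty$ for some $s>0$, then $r^{3/2}\lambda^{-r}p(r,E)$ has a positive and finite limit.
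\end{enumerate}
\end{proposition}

We derive two consequences first. One says that the mere finiteness of $W$ improves to a uniform bound.

\begin{proposition}\label{p.moment}
For $E\in\cN\cap\cL$, we have $K\lambda\le1$ and $\EE W^{1/8}\le C$. As $k\to\infty$, the sum of $f_E(x)^2$ over the vertices of depth at least $k$ tends to $0$ in probability, uniformly in $E$.
\end{proposition}

\begin{proof}
The first inequality follows from \eqref{e.sumrule} and Proposition~\ref{p.main}(ii). On the rooted tree, let $|x|$ denote the depth, and put
\[
q_x=\frac{f_E(x^-)^2+f_E(x)^2}{1+\Gamma^2},\qquad Q=\sum_xq_x.
\]
Then $1\le Q<\infty$ almost surely. Let $m_x\le Q$ be the maximum of $q$ on the path from $o$ to $x$. If $|x|=n$, reading this path backwards gives the chain above, with $q_x=e^{-2S_n}$ and $m_x=e^{2(S_n^*-S_n)}$. Therefore
\[
q_xm_x^{-3/4}=e^{-S_n}e^{-S_n^*-\frac12(S_n^*-S_n)}\le e^{-S_n}e^{-\frac12(2S_n^*-S_n)}.
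\]
There are $K^n$ vertices of depth $n$. Proposition~\ref{p.main}(i) and $K\lambda\le1$ give
\begin{equation}\label{e.Qtail}
\EE\Big[Q^{-3/4}\sum_{|x|\ge k}q_x\Big]\le C\sum_{n\ge k}\frac{(K\lambda)^n}{(1+n)^{3/2}}\le \frac{C}{(1+k)^{1/2}}.
\end{equation}
For $k=0$ this reads $\EE Q^{1/4}\le C$. Also $W\le(1+\Gamma^2)Q$, and $\EE(1+\Gamma^2)^{1/4}\le C$ by Lemma~\ref{l.xi}. The Cauchy--Schwarz inequality gives $\EE W^{1/8}\le C$. The last assertion follows from \eqref{e.Qtail}, since $Q$ and $\Gamma$ are tight.
\end{proof}

The other consequence identifies the edge. Its proof uses the fractional moment method of \cite{AM,AW}, and a continuity argument in the spirit of \cite{AL}.

\begin{proposition}\label{p.open}
If $E\in\cN\cap\cL$ and $K\lambda(E)<1$, then $E$ is an interior point of $\cL$.
\end{proposition}

\begin{proof}
Choose $s\in(0,1)$ with $K\lambda^s<1$, and let $C_s=\sup_{t\in\mathbb C}\EE|V(0)-t|^{-s}$. For $\operatorname{Im}\zeta>0$ or $\zeta=E$, define $\xi_j(\zeta)$ as above with $\zeta$ in place of $E$. Let $\Delta_n(\zeta)$ be the determinant of the tridiagonal matrix with diagonal $\xi_1,\dots,\xi_n$ and off-diagonal entries $-1$. Put $a_n(\zeta)=\EE|\Delta_n|^{-s}$, with $a_0=1$.

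Expand the determinant along one row, and integrate over the potential in that row. This gives
\begin{equation}\label{e.submult}
a_{n+1+k}\le C_s\,a_na_k,\qquad \EE|f_\zeta(x)|^s\le C_s\,a_{|x|}.
\end{equation}
For the second bound, note that $1/f_\zeta(x)$ is such a determinant of size $|x|+1$, whose last diagonal entry includes all $K$ children of $x$. In particular $a_n\le C_s^n$. The same is true with any exponent in $(s,1)$, so the variables $|\Delta_n(\zeta)|^{-s}$ are uniformly integrable in $\zeta$.

At $\zeta=E$, we have $\Delta_n=\varphi_{n+1}$ for the chain started from $z_0=\infty$. Lemma~\ref{l.xi} implies $\EE|\xi_n-t|^{-s}\le C(1+|t|)^{-s}$ for real $t$. By Jensen's inequality and \eqref{e.lambda},
\[
a_n(E)\le C\,\EE_\infty e^{-sS_{n-1}}\le C\lambda^{sn}.
\]
So we can fix $n$ such that $F(\zeta):=C_sK^{n+1}a_n(\zeta)$ satisfies $F(E)\le\frac18$. By \eqref{e.submult}, there is $C'$ such that
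\begin{equation}\label{e.good}
F(\zeta)\le\tfrac12\quad\Longrightarrow\quad\sum_x\EE|f_\zeta(x)|^s\le C'.
\end{equation}

Now $\Gamma(\zeta)-\Gamma(E)=(E-\zeta)\sum_xf_E(x)f_\zeta(x)$. If $F(\zeta)\le\frac12$, then \eqref{e.good} and the Cauchy--Schwarz inequality give
\[
\EE|\Gamma(\zeta)-\Gamma(E)|^{s/2}\le C'|\zeta-E|^{s/2}.
\]
By uniform integrability, $F(\zeta)\to F(E)$ as $\zeta\to E$ within the set $\{F\le\frac12\}$. Hence $F$ takes no value in $(\frac14,\frac12]$ on some half-disc $\{|\zeta-E|<\delta,\ \operatorname{Im}\zeta>0\}$. But $F$ is continuous on the half-disc, and $F(E+i\eta)\to F(E)$ as $\eta\downarrow0$. So $F\le\frac14$ on the whole half-disc. By \eqref{e.good}, $\EE\|f_\zeta\|^s\le C'$ there. Monotone convergence gives $\EE W(E')^{s/2}\le C'$ for all real $E'$ with $|E'-E|<\delta$.
\end{proof}

\section{Derivation of the asymptotic formula}\label{s.asy}

It remains to analyze \eqref{e.expfun}. The increments of $S$ are neither independent nor centered, and we deal with these two points before rotating the path.

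\subsection{Approximation by a random walk}

Let $\omega(dz)=dz/(\pi(1+z^2))$ be the uniform measure on the projective line, and define $\sT h(z)=\EE_z[e^{-S_1}h(z_1)]$.

\begin{lemma}\label{l.PF}
We have $\EE_ze^{-2S_1}\le C$. There is an integer $m\ge2$ such that, if the $\xi_j$ are taken uniform on $J$, then the law of $z_m$ dominates $c\,\omega$ for every $z_0$. Finally, there are $\lambda\in[c,C]$ and a function $h$ with $c\le h\le1$ and $\sT h=\lambda h$.
\end{lemma}

\begin{proof}
Let $\phi$ be the density of $\xi_1$, and put $a=1/z$. By Lemma~\ref{l.xi},
\[
\EE_ze^{-2S_1}=\int\phi(t+a)\frac{1+a^2}{1+t^2}\,dt\le C.
\]

Let $\xi_0\in(-2,2)$ be the midpoint of $J$. The map $z\mapsto\xi_0-1/z$ is a rotation in a suitable smooth angular coordinate. In this coordinate, the derivative of $z_j$ in $\xi_j$ vanishes only if $z_{j-1}=0$, which cannot happen twice in a row. So $(\xi_1,\xi_2)\mapsto z_2$ is a submersion for every $z_0$. By compactness, the law of $z_2$ dominates $c\,\omega$ on an arc of fixed length, centered at the twice rotated point. Under iteration these arcs grow linearly, and this gives $m$.

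Since $|S_m|\le C$ when all the $\xi_j$ lie in $J$, the kernel of $\sT^m$ with respect to $\omega$ is at least $c$. To bound it above, note that the kernel of $\sT^2$ from $z_0=1/a$ to $z_2=b$ is
\[
\pi\sqrt{(1+a^2)(1+b^2)}\int\phi(t+a)\,\phi(b+1/t)\,\frac{dt}{|t|}.
\]
Let $G(a,b)=\int\phi(t+a)\phi(b+1/t)\,dt$. By the Cauchy--Schwarz inequality and the substitution $t\mapsto1/t$, the last integral is at most $\sqrt{G(a,b)G(b,a)}$. Treating $|1/t|\le|b|/2$ and $|1/t|>|b|/2$ separately, we get $G(a,b)\le C/(1+b^2)$. So the kernel of $\sT^2$ is bounded, and so is that of $\sT^m$.

By Birkhoff's theorem \cite{Bir}, a kernel bounded between two positive constants has an eigenfunction that is bounded above and away from zero, and this eigenfunction is unique up to scalars. Let $h$ be the one for $\sT^m$. Since $\sT h$ is another, $\sT h=\lambda h$. The bounds on $h$ and $\lambda$ follow from those on the kernel.
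\end{proof}

This proves \eqref{e.lambda}. Let $\tP_z$ be the Markov law of $(z_j,w_j)$ whose density on the first $n$ steps, with respect to $\PP_z$, is
\begin{equation}\label{e.tilt}
\lambda^{-n}e^{-S_n}\frac{h(z_n)}{h(z_0)}.
\end{equation}
The density of one step is at least $c$ when $\xi_j\in J$. Also, $\tE_ze^{|S_1|}\le C$ by Lemma~\ref{l.PF}.

We now apply Nummelin's splitting \cite{Num}. Choose small intervals $J_1\subset[\frac12,2]$ and $J_2$ such that $z'+1/z\in J$ whenever $z\in J_1$ and $z'\in J_2$. By Lemma~\ref{l.xi}, there is $\delta\ge c$ such that, for $z\in J_1$, the law of $(z_1,w_1)$ under $\tP_z$ dominates $2\delta\,\mathrm{Unif}(J_2)\otimes\kappa$. Whenever $z_{j-1}\in J_1$, we declare with probability $\delta$ that step $j$ is a \emph{regeneration}, and we then draw $(z_j,w_j)$ from $\mathrm{Unif}(J_2)\otimes\kappa$. Otherwise we use the remaining part of the kernel, which carries at least half of it.

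Let $\sigma_1<\sigma_2<\cdots$ be the regeneration steps. The blocks $(z_j,w_j)_{\sigma_i\le j<\sigma_{i+1}}$ are i.i.d., and independent of what precedes $\sigma_1$. So are the triples
\[
\tau_i=\sigma_{i+1}-\sigma_i,\qquad
X_i=\log\Big|\frac{\varphi_{\sigma_{i+1}}}{\varphi_{\sigma_i}}\Big|,\qquad
A_i=\sum_{\sigma_i\le j<\sigma_{i+1}}w_j\frac{\varphi_j^2}{\varphi_{\sigma_i}^2}.
\]
Indeed, all these ratios are products of the $z_j$ in the block. Note that $A_i\ge1$. Since $z_{\sigma_i-1}\in J_1$, we have
\begin{equation}\label{e.cut}
\big|\log|\varphi_{\sigma_i}|-S_{\sigma_i-1}\big|\le C.
\end{equation}

\begin{lemma}\label{l.blocks}
Let $\Omega=\sum_{j\le\sigma_2}(1+|S_j-S_{j-1}|)$.
\begin{enumerate}
\item[(a)] $\tE_ze^{c\Omega}\le C$. In particular, $\tE e^{c(\tau_1+|X_1|)}\le C$.
\item[(b)] For $l\in\{m+1,m+2\}$, we have $\tP(\tau_1=l,X_1\in\cdot)\ge c\,\nu_l$, where $\nu_l$ is an absolutely continuous probability measure that does not depend on $E$.
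\item[(c)] $\tE X_1=0$ and $\lambda<1$.
\item[(d)] If $W$ has a finite moment of some positive order, then so does $A_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{l.PF}, any $m+1$ consecutive steps contain a regeneration with conditional probability at least $c$. So $\tP_z(\sigma_2=n)\le Ce^{-cn}$. For small $\eps$, Jensen's inequality and the Markov property give $\tE_z\exp(2\eps\sum_{j\le n}|S_j-S_{j-1}|)\le C^{2\eps n}$. Apply the Cauchy--Schwarz inequality and sum over $n$. The bound on $X_1$ follows from \eqref{e.cut}.

(b) Start uniformly in $J_2$, take $l-1$ steps with $\xi_j$ uniform on $J$, and keep the paths that end in $J_1$. This defines an absolutely continuous measure on $\R^l$, which is nonzero by Lemma~\ref{l.PF} and does not depend on $E$. The law of a block dominates $c$ times this measure. Since $X_1$ is the sum of the $\log|z_j|$ over the block, (b) follows.

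(c) A matrix $M\in SL_2(\R)$ acts on the projective line with Jacobian $\|M\mathbf e\|^{-2}$ at the unit vector $\mathbf e$. Also, $M$ and $M^{-1}$ have the same singular values. This gives the classical symmetry
\[
\int\|M\mathbf e\|^{-s}\,d\omega=\int\|M\mathbf e\|^{-(2-s)}\,d\omega.
\]
Apply it to the product of the first $n$ transfer matrices, take the expectation, and differentiate at $s=1$. By \eqref{e.tilt},
\[
\int\tE_z\Big[\frac{h(z)}{h(z_n)}\,\frac{S_n}n\Big]\,\omega(dz)=0.
\]
By the law of large numbers, $S_n/n\to\tE X_1/\tE\tau_1$ in probability. The convergence holds in $L^1$, since $S_n/n$ is bounded in $L^2$. As $h(z)/h(z_n)\in[c,C]$, the limit must be $0$.

Next, \eqref{e.tilt} gives $\tE_ze^{S_n}\le C\lambda^{-n}$. By (b) and the central limit theorem for regenerative sums, $S_n/\sqrt n$ has a nondegenerate centered Gaussian limit. So $\tE_ze^{S_n}\to\infty$, and $\lambda<1$.

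(d) If $\EE W^s<\infty$, then $\tE_zw_1^{s/2}$ is bounded in $z$, by the Cauchy--Schwarz inequality and Lemma~\ref{l.PF}. Hence $\tE_z\sum_{j\le\sigma_2}w_j^{s/2}<\infty$. Since $A_1\le Ce^{2\Omega}\sum_{j\le\sigma_2}w_j$, the claim follows from (a) and H\"older's inequality.
\end{proof}

\subsection{Spitzer's formula and exponential functional of random walk}

Put
\[
T_N=\sum_{i\le N}\tau_i,\qquad R_N=\sum_{i\le N}X_i,\qquad R_N^*=\max_{0\le i\le N}R_i,\qquad \B_N=2R_N^*-R_N.
\]
The process $\B$ is Pitman's transform of the walk, and is our counterpart of the Bessel-3 process. For a function $F$ of a finite sequence of blocks, define
\[
\sU_n[F]=\sum_{N\ge0}\tE\big[F(\text{first $N$ blocks});\,T_N=n\big].
\]
We drop the index $N$ inside $\sU_n$.

\begin{lemma}\label{l.spitzer}
For $a>0$, we have $\sU_n[e^{-a\B}]\le C_a(1+n)^{-3/2}$, and $n^{3/2}\sU_n[e^{-a\B}]$ has a positive limit. Moreover, $n^{3/2}\sU_n[G(R^*,R^*-R)]$ converges for every continuous $G$ on $[0,\infty)^2$ such that $e^{a(s+t)}G(s,t)$ is bounded.
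\end{lemma}

\begin{proof}
Spitzer's formula \cite{Spi} states that, for any random walk with i.i.d.\ steps, $0<s<1$ and $a,b>0$,
\[
\sum_{N\ge0}s^N\,\mathbb Ee^{-aR_N^*-b(R_N^*-R_N)}=\exp\sum_{N\ge1}\frac{s^N}N\,\mathbb Ee^{-aR_N^+-bR_N^-}.
\]
Apply it with $s=\tE t^{\tau_1}$ to the law of a block reweighted by $t^{\tau_1}/s$, where $0<t<1$. This gives
\begin{equation}\label{e.spitzer}
\begin{gathered}
\sum_{n\ge0}t^n\,\sU_n\big[e^{-aR^*-b(R^*-R)}\big]=\exp\sum_{n\ge1}t^nd_n,\\
d_n=\sum_{N\le n}\frac1N\,\tE\big[e^{-aR_N^+-bR_N^-};\,T_N=n\big].
\end{gathered}
\end{equation}
The maximum no longer appears in $d_n$.

We first bound $d_n$. By Lemma~\ref{l.blocks}(b),we may mark each block independently with probability $c$, so that a marked block has $\tau=m+1$ and $X$ of law $\nu_{m+1}$. Given the marks and the unmarked blocks, $T_N$ is determined. A sum of $k$ independent variables of law $\nu_{m+1}$ falls in any unit interval with probability at most $Ck^{-1/2}$, by the Kolmogorov--Rogozin inequality. Therefore
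\begin{equation}\label{e.conc}
\tP(T_N=n,\,R_N\in[y,y+1])\le CN^{-1/2}\,\tP(T_N=n)+Ce^{-cN}.
\end{equation}
The terms with $N\le c'n$ are exponentially small in $n$ if $c'$ is small, by Lemma~\ref{l.blocks}(a). Since $\sum_N\tP(T_N=n)\le1$, we get $d_n\le C_{a,b}\,n^{-3/2}$.

For the limit, fix $E$ and let $\bar\tau=\tE\tau_1$. By Lemma~\ref{l.blocks}(b), the characteristic function of $(\tau_1,X_1)$ has modulus $1$ only on $2\pi\Z\times\{0\}$. Stone's local limit theorem \cite{Sto} then says that, for a bounded interval $Q$ and uniformly in $n$,
\[
N\,\tP(T_N=n,\,R_N\in Q)-|Q|\,\mathsf n\Big(\frac{n-N\bar\tau}{\sqrt N},0\Big)\to0\qquad\text{as }N\to\infty.
\]
Here $\mathsf n$ is the centered Gaussian density with the covariance of $(\tau_1,X_1)$. We use this for $|n-N\bar\tau|\le\Lambda\sqrt n$. By \eqref{e.conc} and Kolmogorov's maximal inequality, the other values of $N$ contribute at most $C\Lambda^{-2}n^{-3/2}$ to $d_n$, up to an exponentially small term. The bound \eqref{e.conc} also lets us approximate the exponential weight by step functions. Letting $n\to\infty$ and then $\Lambda\to\infty$, we obtain
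\[
n^{3/2}d_n\to d:=\Big(\frac1a+\frac1b\Big)\Big(\frac{\bar\tau}{2\pi\,\tE X_1^2}\Big)^{1/2}.
\]

Let $\bar d=\sum_nd_n$. If $k$ positive integers add up to $n$, one of them is at least $n/k$. So the $k$-fold convolution of $(d_n)$ is at most $Ck^{5/2}\bar d^{\,k-1}n^{-3/2}$. For fixed $k$, it is asymptotic to $k\bar d^{\,k-1}d\,n^{-3/2}$, by induction on $k$. Expanding the exponential in \eqref{e.spitzer} gives the upper bound of the lemma, and
\[
n^{3/2}\,\sU_n\big[e^{-aR^*-b(R^*-R)}\big]\to d\,e^{\bar d}>0.
\]
Finally, $e^{a(s+t)/2}G(s,t)$ vanishes at infinity, so it is a uniform limit of linear combinations of decaying exponentials. This gives the last assertion.
\end{proof}

For $\alpha\ge0$ and $\beta\ge1$, define
\[
\Xi=\alpha+\sum_{i=1}^NA_ie^{2R_{i-1}}+\beta e^{2R_N},\qquad U_n(\alpha,\beta)=\sU_n\big[e^{R}/\Xi\big].
\]

\begin{lemma}\label{l.U}
We have $\limsup_nU_n(\alpha,\beta)^{1/n}\ge1$. If $A_1$ has a finite moment of some positive order, then $n^{3/2}U_n(\alpha,\beta)$ converges to a limit $U(\alpha,\beta)\in(0,\infty)$.
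\end{lemma}

\begin{proof}
The constants in this proof may depend on $E$. Suppose that the first claim fails. Since $T_N\ge N$, we then have $\sum_N\theta^N\tE[e^{R_N}/\Xi]<\infty$ for some $\theta>1$. Take $\eps>0$ with $e^{4\eps}<\theta$. Choose $\Lambda$ so large that $\tP(A_1\le\Lambda)\ge e^{-\eps}$ and $|\tE[X_1\mid A_1\le\Lambda]|<\eps$. By the law of large numbers, the event that $A_i\le\Lambda$ and $|R_i|\le\eps N$ for all $i\le N$ has probability at least $\frac12e^{-\eps N}$ for large $N$. On this event, $e^{R_N}/\Xi\ge e^{-3\eps N}/(\alpha+\beta+N\Lambda)$, which is a contradiction.

Now assume the moment condition, and fix a small $\eps\in(0,1)$. We show that the middle of the path contributes little to $\Xi$. For $k\ge0$, let
\[
Y_k=\sum_iA_i^\eps e^{2\eps(R_{i-1}-R_N^*)},
\]
where the sum is over $1\le i\le N$ with $k<i\le N-k+1$. We claim that
\begin{equation}\label{e.middle}
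\sU_n\big[e^{-\eps\B}Y_k\big]\le C(1+k)^{-1/2}n^{-3/2}.
\end{equation}
Let $\B'$ and $\B''$ be the Pitman transforms of the walks formed by the blocks before $i$ and after $i$. Then
\[
\B_N+2(R_N^*-R_{i-1})=(2R_N^*-R_{i-1})+(2R_N^*-R_{i-1}-R_N)\ge\B'+\B''+X_i.
\]
Also, $\tE[A_1^\eps e^{-\eps X_1};\tau_1=l]\le Ce^{-cl}$ by H\"older's inequality. By Lemma~\ref{l.spitzer}, the left side of \eqref{e.middle} is at most
\[
C\sum_{\substack{n_1+l+n_2=n\\ n_1\ge k,\ n_2\ge k-1}}(1+n_1)^{-3/2}e^{-cl}(1+n_2)^{-3/2}.
\]
One of $n_1,l,n_2$ is at least $n/3$, and \eqref{e.middle} follows.

For $k\ge1$ and $N\ge2k$, let $\Xi_k$ be obtained from $\Xi$ by replacing the terms with $k<i\le N-k$ by the single term $\max_{k\le i\le N-k}e^{2R_i}$. Both $\Xi$ and $\Xi_k$ are at least $e^{2R_N^*}$, so
\[
\Big|\frac{e^{R_N}}{\Xi}-\frac{e^{R_N}}{\Xi_k}\Big|\le e^{-\B_N}\min\big(1,e^{-2R_N^*}|\Xi-\Xi_k|\big)\le e^{-\eps\B_N}Y_k.
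\]
The terms with $N<2k$ are exponentially small in $n$. By \eqref{e.middle}, it is enough to prove that $n^{3/2}\sU_n[e^R/\Xi_k;\,N\ge2k]$ converges for each $k$.

Condition on the first $k$ and the last $k$ blocks. Then $e^{R_N}/\Xi_k$ is a continuous function of the pair $(R^*,R^*-R)$ of the middle blocks. It is at most $e^{-\eps\B_N}$, and hence at most $e^{\eps\sum|X_i|}e^{-\eps\B^{\rm mid}}$, where the sum is over the $2k$ outer blocks. Lemma~\ref{l.spitzer} gives convergence for fixed outer blocks. Dominated convergence applies by Lemma~\ref{l.blocks}(a) and the inequality
\begin{equation}\label{e.dom}
n^{3/2}(1+n-l)^{-3/2}\le(1+l)^{3/2},\qquad 0\le l\le n.
\end{equation}

It remains to check that the limit is positive. If $Y_0\le\Lambda$, then $\Xi\le(\alpha+\beta+\Lambda^{1/\eps})e^{2R_N^*}$. By Lemma~\ref{l.spitzer} and \eqref{e.middle},
\[
\sU_n[e^{-\B};\,Y_0\le\Lambda]\ge(c-C/\Lambda)\,n^{-3/2}
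\]
for large $n$. Take $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
We have already shown \eqref{e.lambda} and $c\le\lambda<1$. If $\sigma_1\le r$, the first $r$ steps split into an initial piece of length $k=\sigma_1-1$, then $N$ complete blocks, and then the first $l\ge1$ steps of a block with $\tau\ge l$. Put
\[
X_0=\log|\varphi_{\sigma_1}|,\qquad X'=S_r-\log|\varphi_{\sigma_{N+1}}|.
\]
These depend only on the initial piece and on the final piece, respectively. We have $S_r=X_0+R_N+X'$ and $S_r^*\ge X_0+R_N^*$, so
\begin{equation}\label{e.ends}
2S_r^*-S_r\ge\B_N-|X_0|-|X'|.
\end{equation}
By Lemma~\ref{l.blocks}(a) and \eqref{e.cut}, for small $\eps$,
\begin{equation}\label{e.endmom}
\tE_z[e^{\eps|X_0|};\,\sigma_1=k+1]\le Ce^{-ck},\qquad \tE[e^{\eps|X'|};\,\tau\ge l]\le Ce^{-cl}.
\end{equation}
Lemma~\ref{l.spitzer} now yields
\[
\tE_ze^{-\eps(2S_r^*-S_r)}\le Ce^{-cr}+C\sum_{k+l\le r}\frac{e^{-c(k+l)}}{(1+r-k-l)^{3/2}}\le\frac{C}{(1+r)^{3/2}}.
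\]
The left side decreases in $\eps$. In view of \eqref{e.tilt}, this proves (i).

Next, \eqref{e.expfun} and \eqref{e.tilt} give
\[
\lambda^{-r}p(r,E)=\tE\Big[\chi\,\frac{e^{S_r}}{D_r}\Big],\qquad
\chi=\varphi_1^2\,\varrho(E-\Sigma'-1/z_r)\frac{h(z_0)}{h(z_r)}\le C.
\]
Here $(z_0,W_{x_{r+1}})$ and $(\Sigma',w')$ keep their original laws, which do not depend on $r$. We include them in the initial piece and in the final piece, respectively. Then $D_r=e^{2X_0}\Xi$, where $\alpha\ge0$ is a function of the initial piece and $\beta\ge1$ is a function of the final piece. So
\begin{equation}\label{e.decomp}
\begin{aligned}
\lambda^{-r}p(r,E)=\sum_{k+l\le r}\tE\big[\chi\,e^{X'-X_0}\,U_{r-k-l}(\alpha,\beta);\ &\sigma_1=k+1,\ \tau\ge l\big]\\
&+O(e^{-cr}).
\end{aligned}
\end{equation}
The expectation is over the two independent end pieces, and the error term is nonnegative.

For $l=m+1$, the law of the last $z_j$ of the final piece dominates $c\,\omega$. Since $\varrho$ integrates to $1$, we have $\chi>0$ with positive probability for this $l$ and some $k$. As $U_n$ decreases in $\alpha$ and $\beta$, it follows that $\lambda^{-r}p(r,E)\ge c_EU_{r-k-l}(\alpha_0,\beta_0)$ for some fixed $c_E>0$, $\alpha_0$ and $\beta_0$. Lemma~\ref{l.U} gives (ii).

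Finally, \eqref{e.Dlower} and \eqref{e.ends} show that
\[
e^{X'-X_0}U_n(\alpha,\beta)\le Ce^{\eps(|X_0|+|X'|)}(1+n)^{-3/2}.
\]
Under the assumption of (iii), Lemma~\ref{l.blocks}(d) lets us apply Lemma~\ref{l.U} inside \eqref{e.decomp}. By \eqref{e.dom}, \eqref{e.endmom} and dominated convergence, $r^{3/2}\lambda^{-r}p(r,E)$ tends to
\[
\sum_{k\ge0,\ l\ge1}\tE\big[\chi\,e^{X'-X_0}\,U(\alpha,\beta);\ \sigma_1=k+1,\ \tau\ge l\big]\in(0,\infty).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}}

A compact subset of $\cI$ is covered by finitely many neighborhoods $\cN$, so it suffices to work in one of them.

Let $E_k\in\cN\cap\cL$ converge to $E$. By Fatou's lemma, $W(E)\le\liminf_kW(E_k)$. A second use of Fatou's lemma, with Proposition~\ref{p.moment}, gives $\EE W(E)^{1/8}\le C$. So $E\in\cL$, and $\cL\cap\cI$ is closed in $\cI$. For $K=1$, Lemma~\ref{l.formula} then gives $\cI\subset\cL$.

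Along the same sequence,
\[
|\Gamma(E_k)-\Gamma(E)|\le|E_k-E|\sqrt{W(E_k)W(E)}\to0
\]
in probability. By \eqref{e.rec}, $f_{E_k}(x)\to f_E(x)$ in probability for each $x$. By the last part of Proposition~\ref{p.moment}, the convergence holds in $\ell^2$, in probability. The variables $\Sigma(E_k)$ have uniformly bounded densities. Approximating $\varrho$ in $L^1(\R)$ by continuous functions, we see that $\varrho(E_k-\Sigma(E_k))\to\varrho(E-\Sigma(E))$ in $L^1(\PP)$. Thus $n$ and $p(r,\cdot)$ are continuous, by \eqref{e.np}.

Likewise $\EE_\infty e^{-S_j}$ is continuous in $E$ for each $j$, because $\EE_\infty e^{-2S_j}\le C^j$. By \eqref{e.lambda}, its $j$-th root converges uniformly to $\lambda$. So $\lambda$ is continuous.

By \eqref{e.rec}, the law of $1/\Gamma$ is stationary for the chain $(z_j)$ under $\PP$. It therefore dominates $c\,\omega$, by Lemmas~\ref{l.xi} and~\ref{l.PF}. As $\varrho$ is bounded below on some interval, we obtain $n(E)\ge c$. In particular, $\bar g(r,\cdot)$ is well defined and continuous.

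There are $(K+1)K^{r-1}$ vertices at distance $r\ge1$ from $0$. Proposition~\ref{p.moment} gives $K\lambda\le1$ and verifies the assumption of Proposition~\ref{p.main}(iii). This proves \eqref{e.tail}.

By \eqref{e.expfun}, \eqref{e.Dlower} and Proposition~\ref{p.main}(i),
\[
p(r,E)\le C_0\,\EE e^{-2S_r^*}\le Cr^{-3/2}\lambda^r,
\]
which gives the upper bound in \eqref{e.unif}. For the lower bound, recall that $\|u\|^2=1+\sum_{x\sim0}W_x$. By \eqref{e.np} and Proposition~\ref{p.moment},
\[
p(0,E)\ge\frac{n(E)-C_0\,\PP(\|u\|^2>\Lambda)}{\Lambda}\ge\frac{c-C\Lambda^{-1/8}}{\Lambda}.
\]
We choose $\Lambda$ large and use $n(E)\le C_0$.

Finally, a mobility edge $E_c$ belongs to $\cL$, by closedness, and is not an interior point of $\cL$. Propositions~\ref{p.moment} and~\ref{p.open} force $K\lambda(E_c)=1$, and \eqref{e.edge} follows from \eqref{e.tail}. \qed

\begin{remark}
As $E\to E_c$ within $\cL$, the localization length stays tight, by \eqref{e.unif}. Its mean nevertheless diverges, by \eqref{e.edge}, continuity and Fatou's lemma. The proof of Lemma~\ref{l.U} shows which eigenfunctions are responsible: they have comparable sizes at two distant vertices and are small along the path between them. We have not shown that $K\lambda<1$ at every interior point of $\cL$, nor found the rate at which $1-K\lambda$ vanishes at the edge.
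\end{remark}

\end{document}
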